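\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array,float,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\ket}[1]{\lvert#1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ph}{\operatorname{Ph}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{From Holant signatures to Post's lattice:\\ a complete classification of qubit gate classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
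\maketitle

\begin{abstract}
We determine every class of unitary qubit gates that is closed under circuits, limits, and the use of ancilla states that are returned unchanged. This gives the quantum Post lattice sought by Aaronson, Grier and Schaeffer, under the ancilla rule with which Grier and Schaeffer classified Clifford gates. Up to a one-qubit change of basis, there are seven isolated classes, one non-entangling class for each closed subgroup of $SO(3)$, and four families of monomial classes indexed by descending chains of closed subgroups of the circle.

We attach to a class a gadget-closed set of Boolean Holant signatures. Unless the gates are non-entangling, monomial or Clifford in some basis, these signatures split into unary and binary factors up to arity eight. The class is then determined by the identity component of its group of binary signatures. For monomial classes, a calculus of Hamming-weight changes removes the phases from a generating permutation by one diagonal change of basis. Unlike classical reversible classes, some quantum classes are not finitely generated, and we identify all of them.
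\end{abstract}

\section{Introduction}
A set of quantum gates generates further gates. One may wire its members into circuits, pass to limits, and borrow ancilla qubits in a fixed state, provided that this state is handed back. The resulting gates form a \emph{class}. For example, CNOT generates the Pauli gate $Z$: a target in the state $\ket-$ is unchanged and returns a sign to the control. The classification problem asks for a list of all classes.

The classical versions are solved. Post~\cite{Post} listed the classes of Boolean functions, and Aaronson, Grier and Schaeffer~\cite{AGS} listed those of reversible gates. The latter authors posed the qubit problem as the goal behind their work, and noted that it was open even for gates on one and two qubits. Grier and Schaeffer~\cite{GS} found the $57$ classes of Clifford gates. Other results answer coarser questions. They test universality~\cite{Jeandel,Ivanyos,KFG}, treat two-qubit Hamiltonians~\cite{CLMO,BMZ}, or show that particular symmetric interactions generate all symmetric gates with ancillas~\cite{Marvian,MLH}. Most recently, Liu and Meng~\cite{LM} derived a dichotomy for exact circuit amplitudes from the Boolean Holant dichotomy~\cite{LMW}. Their theorem classifies the cost of evaluating circuits, rather than the gates that circuits produce.

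Our starting point is a method from Holant theory. Zhou~\cite{Zhou} organizes a gadget-closed set of signatures by the group of its binary members, and then asks whether its quaternary members decompose. When they do, a smallest signature that is not a product of binaries is severely restricted, and the Reed--Muller code on eight ports emerges as an exception. We apply this method to the signatures whose tensor powers are \emph{fixed} by the gates of a class. In this setting the binary group is the symmetry group of the gates. An indecomposable two-copy quaternary gadget forces monomial or non-entangling gates, and the Reed--Muller exception forces Clifford gates.

\medskip
\noindent\textbf{Main result (Theorem~\ref{thm:main}).} Up to a one-qubit change of basis, every class of qubit gates is exactly one of the classes in Table~\ref{tab:classes}.
\medskip

Call a set of gates \emph{exceptional} if, in some common one-qubit basis, its members are all non-entangling, all monomial, or all Clifford. Table~\ref{tab:proof} shows how the proof divides.

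\begin{table}[H]\centering
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.27\textwidth}>{\raggedright\arraybackslash}p{.42\textwidth}l@{}}
\toprule
Branch & Method & Result\\\midrule
Non-exceptional & Binary factorization, eighth moments, reference states & Theorem~\ref{thm:generic}\\
Non-entangling or Clifford & Factor extraction and \cite{GS} & Lemma~\ref{lem:easy}\\
Monomial, non-affine & Phase kickback & Theorem~\ref{thm:nonaffine}\\
Monomial, affine & Calculus of weight changes & Theorem~\ref{thm:affine}\\
\bottomrule
\end{tabular}
\caption{The branches of the classification.}\label{tab:proof}
\end{table}

Two obstacles arise. First, a gate group on $N$ qubits can fix tensors that are not combinations of powers of signatures. We show that these extra tensors disappear on the subspace generated by a bounded number of singlets. On that subspace, a theorem of Guralnick and Tiep~\cite{GT} identifies the semisimple part of the group. Second, a monomial class may contain a permutation only together with phases. We prove that, for an affine generator, these phases are a multiple of the change in Hamming weight, modulo the diagonal gates of the class.

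Several ingredients have earlier sources. The analysis of binary factors and the eight-port exception in~\cite{Zhou} build on Cai, Fu and Shao~\cite{CFS} and Shao and Cai~\cite{SC}. Attaching a polynomial ideal to a gate set and applying~\cite{GT} is due to Jeandel~\cite{Jeandel} and Ivanyos~\cite{Ivanyos}. Lemma~\ref{lem:twocopy} uses the tensorization behind Beigi's maximal correlation~\cite{Beigi}. Proposition~\ref{prop:matching} uses the Pauli parity rule of~\cite{HGS}, and its last step is close to Rains's uniqueness theorem for the four-qubit code~\cite{Rains}. That the Reed--Muller code gives a Clifford invariant is classical~\cite{NRS}. Reference states~\cite{BRS} and phase catalysis~\cite{BCHK} are standard devices.

The theorem concerns qubits and arbitrary ancilla states. Restricting the ancillas to basis states gives a finer lattice, which we do not determine. Through~\cite{GT}, the proof depends on the classification of finite simple groups.

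Section~\ref{sec:prel} sets up the model and records the imported theorems. Section~\ref{sec:main} presents the list. Sections~\ref{sec:generic} and~\ref{sec:exceptional} show that it is complete, and Section~\ref{sec:conclusion} draws consequences.

\section{Preliminaries}\label{sec:prel}
\subsection{Definitions and notations}
Let $V=\C^2$. A gate of arity $k\ge1$ is a unitary on $V^{\otimes k}$. Its entries are arbitrary complex numbers.

\begin{definition}
A set $\CC$ of gates is a \emph{class} if the following hold.
\begin{enumerate}
\item For each $k$, its gates of arity $k$ form a closed subgroup of $U(2^k)$ containing the scalars and the wire permutations.
\item It is closed under tensor products.
\item (Ancilla rule.) If $U\in\CC$ and a unit vector $\psi$ satisfies $U(v\otimes\psi)=U'v\otimes\psi$ for all $v$, then $U'\in\CC$.
\end{enumerate}
\end{definition}
These are the rules of~\cite{GS}, with limits added. Inverses cost nothing, since $U^{-1}$ is a limit of powers of $U$. The \emph{conjugate} of $\CC$ by $W\in U(2)$ replaces each gate $U$ of arity $k$ by $W^{\otimes k}UW^{\dagger\otimes k}$.

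A Pauli string is a tensor product of copies of $I,X,Y,Z$, and its weight is the number of factors other than $I$. A gate is Clifford if conjugation by it permutes the Pauli strings up to sign. It is non-entangling if it is a tensor product of one-qubit gates times a wire permutation. We write $\Ad U$ for conjugation by $U$.

Put $\T=\mathbb R/\mathbb Z$, $e(a)=\exp(2\pi ia)$ and $D_\theta=\operatorname{diag}(1,e(\theta))$. A monomial gate has the form
\[
[\pi,\varphi]:\ \ket x\longmapsto e(\varphi(x))\ket{\pi(x)},
\]
where $\pi$ permutes $\{0,1\}^k$ and $\varphi:\{0,1\}^k\to\T$. We identify $\pi$ with $[\pi,0]$ and write $|x|$ for Hamming weight. Affine always means affine over $\mathbb F_2$. In sums and products, the values of an affine form are read as the integers $0,1$. For even $k$, the linear permutation $T_k$ flips all $k$ bits when $|x|$ is odd and otherwise does nothing. The permutation CNOTNOT sends $(c,y,z)$ to $(c,y\oplus c,z\oplus c)$.

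Every $\varphi$ has a unique expansion $\sum_Sa_Sx^S$, where $x^S=\prod_{i\in S}x_i$ and $a_S\in\T$.

\begin{definition}
A \emph{chain} is a sequence $A=(A_1\supseteq A_2\supseteq\cdots)$ of closed subgroups of $\T$. Let $\Ph(A)$ consist of the functions with $a_S\in A_{|S|}$ for all nonempty $S$. The chain is \emph{doubling} if
\[
2A_j\subseteq A_{j+1}\quad(j\ge1),\qquad A_1=\{a:2a\in A_2\}.
\]
\end{definition}
Thus a doubling chain is either constantly $\T$, or consists of finite groups with $|A_1|=2|A_2|$ and $|A_j|/|A_{j+1}|\in\{1,2\}$.

\subsection{Fundamental methods}
An ancilla need not be restored, as long as its final state is independent of the input.
\begin{lemma}\label{lem:loose}
If $U\in\CC$ and $U(v\otimes\psi)=U'v\otimes\psi'$ for all $v$, then $U'\in\CC$. In particular, classes are closed under tensor factors.
\end{lemma}
\begin{proof}
Let $\chi$ be an eigenvector of $U'$. Up to a fixed phase, $U\otimes U^{-1}$ maps $v\otimes\psi\otimes\chi\otimes\psi'$ to $U'v\otimes\psi'\otimes\chi\otimes\psi$. Exchange the second and fourth registers and apply the ancilla rule.
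\end{proof}

\begin{lemma}\label{lem:diag}
For each class $\CC$ there is a unique chain $A$ such that $[\mathrm{id},\varphi]\in\CC$ if and only if $\varphi\in\Ph(A)$.
\end{lemma}
\begin{proof}
Let $A_j=\{a:[\mathrm{id},ax_1\cdots x_j]\in\CC\}$. The phase functions of diagonal gates in $\CC$ form a group closed under adding dummy variables and fixing variables to constants. Fixing a variable to $1$ gives $A_{j+1}\subseteq A_j$. Write $\varphi_R$ for $\varphi$ with the variables outside $R$ set to zero. The identity $a_Sx^S=\sum_{R\subseteq S}(-1)^{|S\setminus R|}\varphi_R$ shows that every coefficient lies in the required group. The converse follows by adding monomials.
\end{proof}

\begin{lemma}\label{lem:subst}
The family $\Ph(A)$ is closed under affine substitutions if and only if $2A_j\subseteq A_{j+1}$ for every $j$.
\end{lemma}
\begin{proof}
We have $\bigoplus_{i\in S}x_i=\sum_{\emptyset\ne R\subseteq S}(-2)^{|R|-1}x^R$. Hence a monomial of degree $d>j$ in a product of $j$ affine forms has coefficient divisible by $2^{d-j}$. This proves sufficiency. For necessity, the top coefficient of $a(x_0\oplus x_1)x_2\cdots x_j$ is $-2a$.
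\end{proof}

\subsection{Previous works}
We import three classifications. A \emph{reversible class} is a set of permutations of Boolean cubes closed under composition, wire permutations, adding idle wires, and deleting ancilla bits that are restored. The following statements are part of the main theorem of~\cite{AGS}.

\begin{theorem}[Aaronson--Grier--Schaeffer]\label{thm:AGS}\leavevmode
\begin{enumerate}
\item A reversible class with a non-affine member either consists of all weight-preserving permutations, or contains all permutations preserving weight modulo some $q\ge2$.
\item Suppose a reversible class is affine. If some linear part is not a permutation matrix, the class contains $T_6$. If some linear part is not orthogonal over $\mathbb F_2$, it contains $\mathrm{CNOTNOT}$.
\item $T_4$ and $\mathrm{NOT}$ generate all affine permutations with orthogonal linear part.
\end{enumerate}
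\end{theorem}

Let $\cl{Cl}$ be the set of Clifford gates. Let $\cl{Cl}_4$ be the class generated by $T_4$, the Pauli gates, and a one-qubit gate $C_3$ that permutes $X,Y,Z$ cyclically under conjugation.

\begin{theorem}[Grier--Schaeffer~\cite{GS}]\label{thm:GS}
There are $57$ classes of Clifford gates. Apart from the two distinct classes $\cl{Cl}$ and $\cl{Cl}_4$, each is non-entangling or is monomial in the eigenbasis of $X$, $Y$ or $Z$.
\end{theorem}

\begin{theorem}[Guralnick--Tiep~{\cite[Theorem 1.4]{GT}}]\label{thm:GT}
Let $\ZZ$ be a compact unitary, orthogonal or symplectic group with defining complex module $H$, where $\dim H\ge7$. If a closed subgroup $G$ satisfies $\dim\End_G(H^{\otimes4})=\dim\End_{\ZZ}(H^{\otimes4})$, then $G\supseteq[\ZZ,\ZZ]$.
\end{theorem}
The cited theorem concerns reductive subgroups of $GL(H)$, $O(H)$ and $Sp(H)$. It gives this form because the Zariski closure of a compact $G$ is reductive and meets $U(H)$ in $G$.

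\section{Classification and Main Results}\label{sec:main}
In Table~\ref{tab:classes}, $\Lambda$ is a closed subgroup of $PU(2)\cong SO(3)$. The symbol $\Delta_A$ denotes the gates $[\mathrm{id},ax_1\cdots x_j]$ with $j\ge1$ and $a\in A_j$. The last four rows consist of the gates $[\pi,\varphi]$ with $\varphi\in\Ph(A)$ and $\pi$ as indicated.

\begin{table}[H]\centering
\begin{tabular}{@{}l>{\raggedright\arraybackslash}p{.55\textwidth}l@{}}
\toprule
Class & Members & Generators\\\midrule
$\cl{All}$ & all gates & $\sqrt{\mathrm{SWAP}},X,Z$\\
$\cl{Cons}$ & gates commuting with Hamming weight & $\sqrt{\mathrm{SWAP}},Z$\\
$\cl{Rot}$ & gates commuting with $g^{\otimes k}$ for all $g\in U(2)$ & $\sqrt{\mathrm{SWAP}}$\\
$\cl{Cl}$ & Clifford gates & $\mathrm{CNOT},C_3,D_{1/4}$\\
$\cl{Cl}_4$ & see Theorem~\ref{thm:GS} & $T_4,C_3,X,Z$\\
$\cl{Mon}$ & monomial gates & Toffoli\\
$\cl{Mon}\cap\cl{Cons}$ & weight-preserving monomial gates & Fredkin\\\midrule
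$\cl{Prod}(\Lambda)$ & non-entangling gates with all factors in $\Lambda$ & $\Lambda$\\\midrule
$\cl{Aff}(A)$ & $\pi$ affine; $A$ doubling & $\Delta_A,X,\mathrm{CNOT}$\\
$\cl{Orth}(A)$ & $\pi$ affine with orthogonal linear part; $A$ doubling & $\Delta_A,X,T_4$\\
$\cl{Not}(A)$ & $\pi$ a wire permutation with NOTs; $A_2\ne0$ & $\Delta_A,X$\\
$\cl{Diag}(A)$ & $\pi$ a wire permutation; $A_2\ne0$ & $\Delta_A$\\
\bottomrule
\end{tabular}
\caption{All classes of qubit gates, up to conjugation.}\label{tab:classes}
\end{table}

\begin{theorem}[The classification]\label{thm:main}
Each entry of Table~\ref{tab:classes} is a class with the indicated generators. Every class of qubit gates is conjugate to exactly one entry, where $\Lambda$ is taken up to conjugacy.
\end{theorem}

We first check that the entries are classes and that they are different.

\begin{proposition}\label{prop:closed}
Each entry of Table~\ref{tab:classes} is a class.
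\end{proposition}
\begin{proof}
The group properties are clear, using Lemma~\ref{lem:subst} for $\cl{Aff}(A)$ and $\cl{Orth}(A)$. Suppose $U(v\otimes\psi)=U'v\otimes\psi$ for all $v$. Then every operator $O$ on all the wires satisfies
\begin{equation}\label{eq:compress}
U'\langle\psi|O|\psi\rangle U'^\dagger=\langle\psi|UOU^\dagger|\psi\rangle .
\end{equation}
Taking for $O$ the sum of a fixed one-qubit operator over all wires handles $\cl{Cons}$ and $\cl{Rot}$. Taking a Pauli string or a diagonal operator on the input wires handles $\cl{Cl}$ and $\cl{Mon}$. For $\cl{Prod}(\Lambda)$, take a nonzero traceless operator on one input wire. Its image cannot lie on an ancilla wire, since the left side of~\eqref{eq:compress} is not scalar. So $U'$ has the same factors as $U$ on the input wires.

It remains to treat the four chain families. Write $U=[\pi,\varphi]$ and $U'=[\pi',\lambda]$, with $\lambda(0)=0$ after absorbing a constant. Let $\Sigma$ be the support of $\psi$, and let $e(\gamma(y))$ be the phase of $\psi$ at $y\in\Sigma$. Then
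\[
\pi(x,y)=(\pi'(x),\,Jx\oplus\kappa(y))\qquad(y\in\Sigma),
\]
where $J$ is linear and $\kappa$ is affine. For each $x$, the second component permutes $\Sigma$. Thus $\pi'$ is affine, and
\begin{equation}\label{eq:phase}
\lambda(x)=\varphi(x,y)+\gamma(y)-\gamma(Jx\oplus\kappa(y))+\text{const}\qquad(y\in\Sigma).
\end{equation}
For $\cl{Diag}(A)$ and $\cl{Not}(A)$, bijectivity of $\pi'$ forces $\pi$ to keep the input wires among themselves. Then $J=0$, and~\eqref{eq:phase} gives $\lambda\in\Ph(A)$.

Now let $A$ be doubling. The map $\kappa$ permutes $\Sigma$, so it has an affine inverse on the affine hull of $\Sigma$. Extend that inverse to an affine map $\kappa'$, and put
\[
F(x,z)=\varphi(x,\kappa'z)-\varphi(0,\kappa'z).
\]
By Lemma~\ref{lem:subst}, $F\in\Ph(A)$. Equation~\eqref{eq:phase} becomes
\begin{equation}\label{eq:cocycle}
\lambda(x)=F(x,z)+\gamma(z)-\gamma(z\oplus Jx)\qquad(z\in\Sigma).
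\end{equation}
Let $u_i$ be the unit strings. Fix $z_0\in\Sigma$ and put $z_i=z_{i-1}\oplus x_iJu_i\in\Sigma$. Apply~\eqref{eq:cocycle} to each pair $(x_iu_i,z_{i-1})$ and telescope:
\[
\lambda(x)-\sum_ix_i\lambda(u_i)=F(x,z_0)-\sum_iF(x_iu_i,z_{i-1})\in\Ph(A).
\]
For bits $t,t'$ we have $F(tu_i,z_0\oplus t'Ju_i)=at+btt'$ with $a\in A_1$ and $b\in A_2$. Adding~\eqref{eq:cocycle} at $(u_i,z_0)$ and $(u_i,z_0\oplus Ju_i)$ gives $2\lambda(u_i)=2a+b$. Since $A$ is doubling, $\lambda(u_i)\in A_1$. Hence $\lambda\in\Ph(A)$.

Finally, suppose the linear part of $\pi$ is orthogonal. Let $E$ be spanned by the differences of elements of $\Sigma$. The linear part maps $0\oplus E$ onto itself. It therefore maps $(x,0)$ to a vector orthogonal to $0\oplus E$, so $Jx\perp E$. Also $Jx'\in E$ for every $x'$. Thus $Jx\cdot Jx'=0$, and the linear part of $\pi'$ is orthogonal.
\end{proof}

\begin{proposition}\label{prop:distinct}
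Different entries are not conjugate, except for $\cl{Prod}(\Lambda)$ with conjugate $\Lambda$.
\end{proposition}
\begin{proof}
The first three entries have different symmetry groups. They are non-exceptional because $\sqrt{\mathrm{SWAP}}$ has the same matrix in every basis and is entangling, non-monomial and non-Clifford. Only the entries $\cl{Prod}(\Lambda)$ lack an entangling gate. The classes $\cl{Cl}_4\subsetneq\cl{Cl}$ have finite projective groups in each arity, so they are not conjugate. Their one-qubit gates preserve no axis of the Bloch sphere, so neither is monomial in any basis.

Suppose $W$ conjugates one monomial entry to another. If either has $A_2\ne0$, it contains a gate $I+c\ket{11}\langle11|$ with $c\ne0$. In a basis unrelated to the standard one by a monomial matrix, all off-diagonal entries of this gate are nonzero. So $W$ is monomial. It then preserves both the chain and the type of the permutations, and the entries coincide. If both have $A_2=0$, the only candidates are $\cl{Aff}(A)$ and $\cl{Orth}(A)$ with $A=(\{0,\frac12\},0,\dots)$. Only the former has an entangling gate of arity two.
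\end{proof}

\section{The non-exceptional classes}\label{sec:generic}
Throughout this section $\CC$ is non-exceptional. Put
\[
\Gamma=\{U\otimes U^{-1}:U\in\CC\}\subseteq\CC .
\]
By Lemma~\ref{lem:loose} and Proposition~\ref{prop:closed}, $\Gamma$ is also non-exceptional. Let $G_N\subseteq\CC$ be the closed group on $N$ wires generated by the wire permutations and all placements of gates from $\Gamma$. The letter $k$ denotes the arity of the gate under discussion.

\subsection{Invariant signatures}
A signature of arity $n$ is a vector $f\in V^{\otimes n}$ with a sign $\tau_j\in\{+,-\}$ on each port. Put $U^+=U$, $U^-=\bar U$ and $U^\tau=\bigotimes_jU^{\tau_j}$. The last operator acts on $(V^{\otimes k})^{\otimes n}\cong(V^{\otimes n})^{\otimes k}$.

We call $f$ \emph{invariant} if $U^\tau f^{\otimes k}=f^{\otimes k}$ for all $U\in\Gamma$. An operator $\rho$ on signed ports is invariant if $\rho^{\otimes k}$ commutes with every $U^\tau$. Invariant operators include $ff^\dagger$ for invariant $f$. They are closed under scalar multiples, products, adjoints, tensor products and partial traces. Complex powers of positive definite invariant operators are also invariant. These operations are our gadgets. A state is a positive semidefinite operator of trace one.

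Tensor factors of a nonzero invariant signature are invariant. Indeed, for such a factor $f$ and $U\in\CC$, the vector $f^{\otimes2k}$ is an eigenvector of $(U\otimes U^{-1})^\tau$. Hence $f^{\otimes k}$ is an eigenvector of $U^\tau$, and the eigenvalues of $U^\tau$ and its inverse cancel.

For $E\subseteq\End V$, write $E^{(p)}$ for its copy on wire $p$.

\begin{lemma}\label{lem:normalizer}
Neither of the following holds. The same is true with $\bar U$ in place of $U$.
\begin{enumerate}
\item For the diagonal algebra $E$ of some orthonormal basis, every $\Ad U$ with $U\in\Gamma$ preserves $E^{\otimes k}$.
\item For some subspace $E\not\subseteq\C I$, every $\Ad U$ with $U\in\Gamma$ preserves $\C I+\sum_pE^{(p)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement makes $\Gamma$ monomial in that basis. In the second, replace $E$ by the traceless part of $\C I+E+E^\dagger$. Then $\sum_pE^{(p)}$ is preserved. If $\dim E=1$, this space generates a diagonal algebra, and the first statement holds. Otherwise it generates the Lie algebra $\bigoplus_p\mathfrak{sl}_2^{(p)}$. Each $\Ad U$ permutes the simple summands, so $U$ is non-entangling. Complex conjugation preserves exceptionality, which gives the last assertion.
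\end{proof}

\subsection{Binary factors and the Reed--Muller obstruction}
We use the following standard fact. If a unital completely positive map $\Phi$ preserves a faithful state, its fixed points form a $*$-algebra. Indeed, for a fixed point $O$, the operator $\Phi(O^\dagger O)-O^\dagger O$ is positive by the Schwarz inequality and has expectation zero. It therefore vanishes, and polarization finishes the argument.

The next lemma studies the quaternary gadget formed from two copies of a state.

\begin{lemma}\label{lem:twocopy}
Let $\rho$ be an invariant state on ports $\{i\}\sqcup S$, with positive definite marginals $\alpha$ on $i$ and $\beta$ on $S$. Define
\[
L(O)=\beta^{-1/2}\tr_i[(O\otimes I)\rho]\,\beta^{-1/2},\qquad
R(O')=\alpha^{-1/2}\tr_S[(I\otimes O')\rho]\,\alpha^{-1/2}.
\]
Then $\rho=\alpha\otimes\beta$ or $RL=\mathrm{id}$. Consequently, a positive definite invariant state is the product of its one-port marginals.
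\end{lemma}
\begin{proof}
Both maps are unital, and each is a completely positive map composed with transposition. So $\Phi=RL$ is unital and completely positive. The maps $L,R$ are adjoint for the inner product $\tr(O_1^\dagger\alpha^{1/2}O_2\alpha^{1/2})$ and its analogue for $\beta$. Thus $\Phi$ is positive semidefinite and preserves the state $\alpha$. Its eigenvalues lie in $[0,1]$, because it does not increase operator norms. Invariance of $\rho$ implies that $\Phi^{\otimes k}$ commutes with $\Ad U^{\tau_i}$ for all $U\in\Gamma$.

Let $E_1$ be the fixed algebra of $\Phi$. The fixed space of $\Phi^{\otimes k}$ is $E_1^{\otimes k}$. By Lemma~\ref{lem:normalizer}, $E_1$ is not a diagonal algebra. So either $\Phi=\mathrm{id}$ or $E_1=\C I$.

In the latter case, suppose the second largest eigenvalue $\mu$ is nonzero, with eigenspace $E$. Since $\mu<1$, the $\mu$-eigenspace of $\Phi^{\otimes k}$ is $\sum_pE^{(p)}$. This contradicts Lemma~\ref{lem:normalizer}. Hence $\Phi$ and $L$ have rank one, so $L(O)=\tr(\alpha O)I$ and $\rho=\alpha\otimes\beta$.

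If $\rho$ is positive definite, $L$ and $R$ send nonzero positive operators to positive definite ones. Then $RL\ne\mathrm{id}$, and every port splits off.
\end{proof}

\begin{lemma}\label{lem:full}
Let $2^{-s}(I+\sigma)$ be an invariant state on $s\ge2$ ports, where $\sigma\ne0$ is a combination of Pauli strings of weight $s$. Then $\sigma^2=3I+2\sigma$, and $s$ is even.
\end{lemma}
\begin{proof}
Write $\sigma=\sum_{a=1}^3P_a\otimes Q_a$, where $P_1,P_2,P_3$ are $X,Y,Z$ on the first port. In Lemma~\ref{lem:twocopy} we have $L(P_a)=Q_a$ and $RL=\mathrm{id}$. So $L$ is an isometry for the normalized trace inner products.

For a real unit vector $(t_a)$, the Hermitian operator $Q=\sum t_aQ_a$ has norm at most one, since $L$ is positive and unital. The normalized trace of $Q^2$ is one. Hence $Q^2=I$, and the $Q_a$ are anticommuting involutions.

The operators $P_a\otimes Q_a$ are thus commuting involutions. Conjugation by $P_a\otimes I$ changes the signs of the other two. If some joint eigenvalue pattern had product $-1$, the pattern $(-1,-1,-1)$ would occur, contradicting $I+\sigma\ge0$. So their product is $I$, which gives $\sigma^2=3I+2\sigma$.

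Two Pauli strings of weight $s$ on $s$ ports commute exactly when their product has even weight. Therefore $\sigma^2$ contains only even weights, and $s$ is even.
\end{proof}

\begin{proposition}\label{prop:matching}
A nonzero invariant signature $f$ of arity $n\le8$ with no unary factor is a tensor product of nonsingular binary invariant signatures.
\end{proposition}
\begin{proof}
It suffices to find one binary factor. Normalize $f$. Its one-port marginals $\rho_j$ are positive definite. Choose a minimal set $T$ of ports whose marginal $\rho$ differs from $\bigotimes_{j\in T}\rho_j$, and put $s=|T|\ge2$. Such a set exists because $ff^\dagger$ has rank one.

The proper marginals of $\rho$ are products and have full rank. Comparing Schmidt ranks gives $2^{s-1}\le2^{n-s+1}$, so $s\le5$. For each $i\in T$, Lemma~\ref{lem:twocopy} with $S=T\setminus\{i\}$ gives $RL=\mathrm{id}$.

Suppose $s=2$. After inserting two transpositions, $RL$ is a composition of completely positive maps on $2\times2$ matrices, with Kraus operators $r_b$ and $l_a$. Every $r_bl_a$ is scalar, and some product is nonzero. So some $r_b$ is invertible, and all $l_a$ are proportional. Hence $\rho$ has rank one, and $f$ has a binary factor on $T$.

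Suppose $s\ge3$. The operator $\tr_i[(\rho_i\otimes I)\rho]$ is invariant and positive definite. All partial traces of $\rho-\bigotimes\rho_j$ vanish and $|S|\ge2$, so this operator has one-port marginals $\tr(\rho_i^2)\rho_j$. By Lemma~\ref{lem:twocopy} it equals $\tr(\rho_i^2)\beta$. Thus $L(\rho_i)$ is scalar. Since $L$ is injective and unital, $\rho_i=I/2$. This holds for every $i\in T$, so $\rho=2^{-s}(I+\sigma)$ as in Lemma~\ref{lem:full}. That lemma leaves only $s=4$.

Name these ports $1,2,3,4$. Define $L,R$ as before for the partition $12\mid34$, and put $\Phi=RL$. This map is unital, completely positive and positive semidefinite. It kills the strings of weight one. On the strings of weight two it acts by a matrix $\Xi$ with eigenvalues in $[0,1]$, and
\[
\tr\Xi=\tfrac1{16}\tr\sigma^2=3 .
\]
Its Choi state $\frac1{16}\sum_PP^T\otimes\Phi(P)$, summed over two-qubit Pauli strings, is invariant for the signs $(-\tau_1,-\tau_2,\tau_1,\tau_2)$. This state also has the form in Lemma~\ref{lem:full}, which now gives $\tr\Xi^2=3$. Therefore $\Xi$ is a projector of rank three.

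The fixed algebra $\mathcal A$ of $\Phi$ is spanned by $I$ and three operators of weight two. A commutator of such operators has weight one, so it must vanish. Hence $\mathcal A$ is a maximal commutative $*$-algebra on $V\otimes V$. Its minimal projectors have no weight-one part, so they project onto four orthogonal maximally entangled vectors.

View these vectors as unitary matrices $b_0,\dots,b_3$. The matrices $b_jb_0^{-1}$ for $j\ge1$ are traceless, unitary and mutually orthogonal. Up to phases, they are the Pauli matrices in some basis. For $U\in\Gamma$, the operator $U^{\tau_1}\otimes U^{\tau_2}$ normalizes $\mathcal A^{\otimes k}$. Thus for each Pauli string $P$ in that basis there is another, $P'$, with
\[
U^{\tau_1}Pb_0^{\otimes k}(U^{\tau_2})^T\ \propto\ P'b_0^{\otimes k}.
\]
Multiply on the right by the inverse of this relation for $P=I$. It follows that $U^{\tau_1}$ is Clifford in that basis. So $\Gamma$ is exceptional, a contradiction.
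\end{proof}

The last case is the Reed--Muller obstruction. Its model is the operator $I+X^{\otimes4}+Y^{\otimes4}+Z^{\otimes4}$, which as an eight-port signature is twice the indicator of $\mathrm{RM}(1,3)$.

\subsection{From signatures to gate groups}
Let $M$ be the group of invertible invariant operators on one positive port, and let $K=M\cap U(2)$. Let $\hat K$ be the group of unitary or antiunitary maps $g$ on $V$ such that $g^{\otimes k}$ commutes with every $U\in\Gamma$. It acts on $V^{\otimes N}$ by $g^{\otimes N}$.

Let $\omega=(\ket{01}-\ket{10})/\sqrt2$. Given $r\ge1$ and $N\ge2r$, let $B_N$ be spanned by the vectors $\omega^{\otimes r}\otimes v$ and their wire permutations. Put
\[
H_N=\operatorname{span}(G_NB_N).
\]
The group $\hat K$ preserves $B_N$ and commutes with $G_N$, so it preserves $H_N$. Let $\ZZ_N$ be the group of unitaries of $H_N$ commuting with $\hat K$. It contains the restriction of $G_N$. Write $H_N^\tau$ for the tensor product with $H_N$ at positive ports and $\bar H_N$ at negative ports.

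\begin{lemma}\label{lem:binary}
If $b$ is a nonsingular binary invariant signature, the orthogonal projection of $b^{\otimes N}$ to $H_N^\tau$ is fixed by $\ZZ_N$.
\end{lemma}
\begin{proof}
By complex conjugation, assume the first port is positive. Regard $b$ as the map $v\mapsto bv$ if the second port is negative, and as $v\mapsto b\bar v$ otherwise. Invariance says that the tensor powers of this map commute with $\Gamma$. Its polar decomposition is $pg$ with $p=(bb^\dagger)^{1/2}$. Here $g\in\hat K$, and $p^{it}\in K$ for all real $t$. Hence $p^{\otimes N}$ and $g^{\otimes N}$ preserve $H_N$ and commute there with $\ZZ_N$.
\end{proof}

\begin{proposition}\label{prop:moments}
There is an $r$ such that, for all $N\ge2r$ and all sign patterns $\tau$ on four or eight ports, $G_N$ and $\ZZ_N$ fix the same vectors in $H_N^\tau$.
\end{proposition}
\begin{proof}
Fix $\tau$ on $n$ ports and put $\mathcal W=V^{\otimes n}$. Let $\mathfrak a\subseteq\C[\mathcal W]$ be the homogeneous ideal generated by the coordinates of $(U^\tau-1)w^{\otimes k}$ for $U\in\Gamma$. Its zeros are the invariant signatures.

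Pair polynomials of degree $N$ with symmetric tensors in $\mathcal W^{\otimes N}$ by $\langle h,w^{\otimes N}\rangle=h(w)$. Since $G_N$ contains the wire permutations, its fixed vectors in $\mathcal W^{\otimes N}$ are exactly the annihilator $\mathfrak a_N^\perp$. A homogeneous primary decomposition $\mathfrak a=\bigcap_\nu\mathfrak q_\nu$ gives
\[
\mathfrak a_N^\perp=\sum_\nu(\mathfrak q_\nu)_N^\perp .
\]
It suffices to show that each summand projects to $\ZZ_N$-fixed vectors of $H_N^\tau$. Let $\mathfrak d_j$ be generated by the $2\times2$ minors of $w$, flattened with port $j$ as the row index. Its nonzero zeros are the signatures with a unary factor at $j$.

\emph{Case 1: some $\mathfrak d_j$ vanishes on the zeros of $\mathfrak q_\nu$.} Then $\mathfrak d_j^r\subseteq\mathfrak q_\nu$ for large $r$. One $r$ serves all the finitely many $\tau$ and $\nu$. Contract $w^{\otimes N}$ with $r$ singlets at port $j$. Every coordinate of the result lies in $\mathfrak d_j^r$. So this contraction kills each $\xi\in(\mathfrak q_\nu)_N^\perp$, and the support of $\xi$ at port $j$ is orthogonal to $B_N$. Here the support is the image of the flattening at that port. It is $G_N$-stable because $\xi$ is fixed. It is therefore orthogonal to $H_N$, or to $\bar H_N$ at a negative port. Thus $\xi$ projects to zero.

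\emph{Case 2: otherwise.} The zero set of $\mathfrak q_\nu$ is irreducible, so it contains a nonzero $w$ with no unary factor. By Proposition~\ref{prop:matching}, $w=b_1\otimes\cdots\otimes b_m$ with nonsingular binary invariants $b_t$. Let $\Omega$ be the orbit of $w$ under $m$ copies of the identity component of $M$. The $t$-th copy acts on the first port of $b_t$, conjugated if that port is negative. Every point of $\Omega$ is a product of nonsingular binary invariants.

We claim that the Zariski tangent space of $\mathfrak a$ at $w$ is the tangent space of $\Omega$. Every vector of $\mathcal W$ is uniquely $\delta w$, where $\delta\in(\End V)^{\otimes m}$ acts on the first ports. It is tangent exactly when $\sum_p\delta^{(p)}$ is fixed by conjugation with the appropriate $U^\pm$ in each of the $m$ slots, for all $U\in\Gamma$.

Write $\delta=\sum_S\delta_S$, where $\delta_S$ is traceless in the slots of $S$ and scalar elsewhere. Conjugation preserves scalar and traceless parts, so each $\sum_p\delta_S^{(p)}$ is fixed separately. If $|S|\le1$, then $\delta_S$ exponentiates into the group defining $\Omega$. Suppose $|S|\ge2$ and $\delta_S\ne0$. Let $E\subseteq\mathfrak{sl}_2$ be its support in a slot $t\in S$. In another slot of $S$, the spaces $\mathfrak{sl}_2^{(p)}$ are independent. Hence $\sum_p\delta_S^{(p)}$ has support $\sum_pE^{(p)}$ in slot $t$. This support is stable under conjugation, contrary to Lemma~\ref{lem:normalizer}. The claim follows.

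The local ring of $\C[\mathcal W]/\mathfrak a$ at $w$ is therefore regular of dimension $\dim\Omega$. So the kernel of the map from $\C[\mathcal W]$ to this ring is the prime ideal $\mathfrak p$ of $\Omega$. For $h\in\mathfrak p$, there is a polynomial $u$ with $u(w)\ne0$ and $uh\in\mathfrak a$. Since $\mathfrak q_\nu$ is primary and vanishes at $w$, it contains $h$. Thus
\[
(\mathfrak q_\nu)_N^\perp\subseteq\mathfrak p_N^\perp=\operatorname{span}\{w'^{\otimes N}:w'\in\Omega\}.
\]
Lemma~\ref{lem:binary} completes the proof.
\end{proof}

Fix this $r$, and let $\mathfrak z_N$ be the Lie algebra of $\ZZ_N$.

\begin{proposition}\label{prop:derived}
For $N\ge\max(2r,8)$, the restriction $G$ of $G_N$ to $H_N$ contains $\exp[\mathfrak z_N,\mathfrak z_N]$.
\end{proposition}
\begin{proof}
The complex-linear operators on $H_N$ commuting with $\hat K$ form a real $*$-algebra. It is a sum of matrix algebras over $\mathbb R$, $\C$ and the quaternions. So $\ZZ_N$ is a product of compact orthogonal, unitary and symplectic groups. Each irreducible complex submodule $H$ of $H_N$ is the defining module of one factor, or its dual, and every factor occurs.

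Since $H$ is $G_N$-stable, it is not orthogonal to $B_N$. Therefore the symmetric group $S_N$ acts nontrivially on $H$. The sign representation does not occur in $V^{\otimes N}$, and every other nontrivial irreducible representation has dimension at least $N-1$. Hence $\dim H\ge7$. Proposition~\ref{prop:moments} on eight ports gives $\End_G(H^{\otimes4})=\End_{\ZZ_N}(H^{\otimes4})$. By Theorem~\ref{thm:GT}, the image of $G$ in each factor contains its derived group.

Write $[\mathfrak z_N,\mathfrak z_N]=\bigoplus_\mu\mathfrak s_\mu$, with one simple algebra for each factor. The semisimple algebra $\mathfrak g'=[\operatorname{Lie}G,\operatorname{Lie}G]$ maps onto each $\mathfrak s_\mu$. If it is not the whole sum, two of these projections have the same kernel. They then define a $G$-equivariant isomorphism $\mathfrak s_\mu\to\mathfrak s_{\mu'}$ with $\mu\ne\mu'$. Complexify it and extend it by zero on the orthogonal complement in $\End H_N$. This gives a $G$-fixed tensor on four ports. The tensor is not fixed by $\ZZ_N$, since $\mathfrak s_\mu$ acts nontrivially on itself and trivially on $\mathfrak s_{\mu'}$. This contradicts Proposition~\ref{prop:moments}.
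\end{proof}

\subsection{Removing the discrete symmetries}
The identity component $K^0$ of $\hat K$ contains the scalars. After a change of basis, it is the scalar group, the diagonal group, or $U(2)$.

\begin{theorem}\label{thm:generic}
The class $\CC$ consists of all gates commuting with $K^0$. Hence it is conjugate to $\cl{All}$, $\cl{Cons}$ or $\cl{Rot}$.
\end{theorem}
\begin{proof}
Let $U\in\CC$ and $g\in K^0$. Since $g$ commutes with $U\otimes U^{-1}$, conjugation by $g^{\otimes k}$ multiplies $U$ by a scalar. Taking determinants shows that this scalar is a $2^k$-th root of unity. By connectedness it is one.

For the converse, we construct a unit vector $\psi=\psi_1\otimes\psi_2$ whose line is fixed by $K^0$ and which satisfies
\begin{equation}\label{eq:reference}
\langle\psi,g\psi\rangle=0\qquad(g\in\hat K\setminus K^0).
\end{equation}
Let $v_0,v_1$ be a real orthonormal basis of the $SU(2)$-fixed subspace of $V^{\otimes4}$. On this subspace, unitary maps $g$ act as scalars, and antiunitary ones act as scalars times complex conjugation. So $\psi_2=(v_0+iv_1)/\sqrt2$ handles all antiunitary $g$.

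If $K^0=U(2)$, no $\psi_1$ is needed. If $K^0$ is diagonal, the other elements of $K$ are antidiagonal, and we take $\psi_1=\ket0$. Otherwise $K/K^0$ is finite. A nontrivial element $g$ has an eigenvalue ratio of some order $q\ge2$. In its eigenbasis, the vector $q^{-1/2}\sum_{j<q}\ket{1^j0^{q-1-j}}$ is orthogonal to its image under $g$. Let $\psi_1$ be the tensor product of these vectors over the nontrivial elements of $K/K^0$.

Now take a gate commuting with $K^0$. Write it as $\exp a$, with $a$ anti-Hermitian and commuting with $K^0$. Put
\[
b=\sum_{g\in\hat K/K^0}g\,(a\otimes\psi\psi^\dagger)\,g^{-1}.
\]
This finite sum is anti-Hermitian and commutes with $\hat K$. By~\eqref{eq:reference}, $b(v\otimes\psi)=av\otimes\psi$.

On four further wires, define
\[
\xi_1=v_0v_1^\dagger+v_1v_0^\dagger,\qquad
\xi_2=v_1v_0^\dagger-v_0v_1^\dagger,\qquad
\xi_3=v_0v_0^\dagger-v_1v_1^\dagger .
\]
On $2r$ more wires, let $\Pi$ project onto $\omega^{\otimes r}$. The operators $b\otimes\xi_1\otimes\Pi$ and $I\otimes\xi_2\otimes\Pi$ are anti-Hermitian, commute with $\hat K$, and are supported on $B_N$. They therefore lie in $\mathfrak z_N$, and their commutator is $2b\otimes\xi_3\otimes\Pi$. By Proposition~\ref{prop:derived}, some gate of $G_N$ agrees with $\exp(b\otimes\xi_3\otimes\Pi)$ on $H_N$. With the ancilla $\psi\otimes v_0\otimes\omega^{\otimes r}$, this gate implements $\exp a$.
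\end{proof}

\section{The exceptional classes}\label{sec:exceptional}
\subsection{Structural preliminary}
\begin{lemma}\label{lem:easy}
A non-entangling class equals $\cl{Prod}(\Lambda)$ for some $\Lambda$. A Clifford class is non-entangling, conjugate to a monomial class, or equal to $\cl{Cl}$ or $\cl{Cl}_4$.
\end{lemma}
\begin{proof}
For the first assertion, let $\Lambda$ be the group of one-qubit gates in the class and extract factors by Lemma~\ref{lem:loose}. The second is Theorem~\ref{thm:GS}.
\end{proof}

From now on $\CC$ is monomial and $A$ is its chain from Lemma~\ref{lem:diag}. The permutations of its gates form a reversible class $\PP$. Conjugation by $D_\theta$ changes neither $\PP$ nor $A$. It sends a permutation $\pi$ to
\begin{equation}\label{eq:twist}
[\pi,\ \theta(|\pi x|-|x|)].
\end{equation}
Say that $\PP$ \emph{computes} a map $F$ if there are $\mu\in\PP$ and a constant string $c$ such that $\mu(x,c)$ begins with $F(x)$ for every $x$.

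\begin{lemma}\label{lem:readout}
If $\PP$ computes $F$, and $[\pi,\varphi]\in\CC$ satisfies $\pi\circ F=F$, then $\varphi\circ F\in\Ph(A)$.
\end{lemma}
\begin{proof}
Apply a gate of $\CC$ with permutation $\mu$, then $[\pi,\varphi]$ on the wires holding $F(x)$, and then the inverse of the first gate. The phases of the first and last gates cancel. So $\ket{x,c}$ is multiplied by $e(\varphi(F(x)))$.
\end{proof}

\subsection{Non-affine case}
\begin{theorem}\label{thm:nonaffine}
If $\PP$ is not affine, then $\CC=\cl{Mon}$ or $\CC=\cl{Mon}\cap\cl{Cons}$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:AGS}, $\PP$ contains all weight-preserving permutations. In particular it contains the cyclic shift of $q$ wires controlled by one further wire. Choose a gate of $\CC$ with this permutation. Let $U_0,U_1$ be its actions on the $q$ strings of weight one, for the two control values.

The matrix $U_0^{-1}U_1$ is a weighted $q$-cycle. Its eigenvalues are $e(a+j/q)$ for some $a$ and all $j$. Using its eigenvectors in Lemma~\ref{lem:loose} gives $a+j/q\in A_1$, and hence $1/q\in A_1$. As $q$ is arbitrary, $A_1=\T$. The Fredkin gate computes every Boolean function, so Lemma~\ref{lem:readout} gives $A_j=\T$ for all $j$. Therefore $\CC$ consists of all monomial gates with permutation in $\PP$.

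If $\PP$ preserves weight, we are done. Otherwise it contains every permutation preserving weight modulo some $q$. Let $y_j=1^j0^{q-1-j}$, with $j$ read modulo $q$. For any permutation $\pi$, the map
\[
(x,y_j)\longmapsto(\pi x,\ y_{j+|x|-|\pi x|}),
\]
extended by the identity on other strings, lies in $\PP$. With the ancilla $q^{-1/2}\sum_j\ket{y_j}$ it implements $\pi$. Thus $\CC=\cl{Mon}$.
\end{proof}

\subsection{Affine case}
The main step removes the phases from a generating permutation.

\begin{lemma}\label{lem:untwist}
Suppose $\PP$ is affine and contains $T$, where $T$ is $\mathrm{CNOTNOT}$ or $T_6$. Then $\Ph(A)$ is closed under affine substitutions, and a conjugate of $\CC$ by some $D_\theta$ contains $T$ itself.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:AGS}, $T_6\in\PP$ in both cases. With zero ancillas, $T_6$ copies a bit and computes the XOR of two bits. So $\PP$ computes every affine map. Lemma~\ref{lem:readout} with $\pi=\mathrm{id}$ proves the first assertion.

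Let $\RR_m$ be the set of pairs of functions
\[
\bigl(\,|\pi F(x)|-|F(x)|,\ \ \varphi(F(x))\,\bigr),\qquad x\in\{0,1\}^m,
\]
where $[\pi,\varphi]\in\CC$ and both $\pi$ and $F$ are linear. The first function has integer values. Tensor products of gates add pairs, and inverse gates negate them. So $\RR_m$ is a group, and these groups are closed under linear substitutions. We claim that
\begin{equation}\label{eq:kernel}
(0,\chi)\in\RR_m\quad\Longleftrightarrow\quad\chi\in\Ph(A).
\end{equation}
Diagonal gates give the implication from right to left. Conversely, if the first function is zero, then $\sum_i(-1)^{(\pi F)_i}=\sum_i(-1)^{F_i}$. Characters are linearly independent, so the coordinates of $\pi F$ are a rearrangement of those of $F$. Compose the gate with that wire permutation and apply Lemma~\ref{lem:readout}.

Put $h(x)=|Tx|-|x|$. For CNOTNOT let $d=2$, and note that
\[
h(c,y,z)=2c-2cy-2cz,\qquad h(c,0,0)-h(c,y,0)=2cy.
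\]
For $T_6$ let $d=3$ and $s_i=x_1\oplus\cdots\oplus x_i$. Since $\sum_{i\ge2}x_is_{i-1}=\lfloor|x|/2\rfloor$, we have
\begin{gather*}
h(x)=s_6(6-2|x|)=4s_6-4\sum_{i=2}^6s_6x_is_{i-1},\\
h(s_3,0,0,0,0,0)-h(x_1,x_2,x_3,0,0,0)=4x_1x_2x_3 .
\end{gather*}
In both cases these identities show two things. First, $h$ is an integer combination of functions $2^{d-1}\ell_1\cdots\ell_d$ with linear forms $\ell_i$, repetitions allowed. Second, $(2^{d-1}x_1\cdots x_d,\chi)\in\RR_d$ for some $\chi$.

Set any $x_i$ to zero in this pair. By~\eqref{eq:kernel}, the restriction of $\chi$ lies in $\Ph(A)$. Hence $\chi\equiv ax_1\cdots x_d$ modulo $\Ph(A)$ for some $a\in\T$. Choose $\theta$ with $2^{d-1}\theta=a$. Substituting linear forms and adding shows that $(h,\theta h)$ is one of our pairs.

Some $[T,\varphi]$ lies in $\CC$, so $(h,\varphi)$ is also such a pair. By~\eqref{eq:kernel}, $\varphi-\theta h\in\Ph(A)$. Thus $[T,\theta h]\in\CC$. By~\eqref{eq:twist}, conjugation by $D_{-\theta}$ turns this gate into $T$.
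\end{proof}

\begin{theorem}\label{thm:affine}
If $\PP$ is affine, then $\CC$ is non-entangling, or a conjugate of $\CC$ by some $D_\theta$ is one of the last four entries of Table~\ref{tab:classes}.
\end{theorem}
\begin{proof}
If $\CC$ contains every permutation of $\PP$ without phases, then it consists of the gates $[\pi,\varphi]$ with $\pi\in\PP$ and $\varphi\in\Ph(A)$. We arrange this in each case.

Suppose every linear part is a permutation matrix. If no NOT occurs, then $\CC=\cl{Diag}(A)$. Otherwise take a gate that flips a wire, undo its wire permutation, and fix its other inputs to zero. Lemma~\ref{lem:loose} gives an antidiagonal one-qubit gate, which becomes $X$ after a diagonal conjugation. Then $\CC=\cl{Not}(A)$. If $A_2=0$, both classes are non-entangling.

Suppose some linear part is not orthogonal. By Theorem~\ref{thm:AGS} and Lemma~\ref{lem:untwist}, we may assume $\mathrm{CNOTNOT}\in\CC$. A target in the state $\ket+$ gives CNOT, and a control in the state $\ket1$ then gives $X$. So $\CC$ contains all affine permutations.

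In the remaining case all linear parts are orthogonal, and we may likewise assume $T_6\in\CC$. The ancilla $(\ket{00}+\ket{11})/\sqrt2$ turns $T_6$ into $T_4$. The ancilla $(\ket{01}+\ket{10})/\sqrt2$ turns $T_4$ into $\mathrm{SWAP}\,(X\otimes X)$, so $X\in\CC$. By Theorem~\ref{thm:AGS}, $\CC$ contains all affine permutations with orthogonal linear part.

In the last two cases we must show that $A$ is doubling. Lemmas~\ref{lem:untwist} and~\ref{lem:subst} give $2A_j\subseteq A_{j+1}$. Suppose $2a\in A_2$, and let $\psi=(\ket{00}+e(a)\ket{11})/\sqrt2$. Starting from $\ket{x}\ket0\psi$, apply the phase $e(-2axy)$, where $y$ is the first bit of $\psi$. Then apply $T_4\in\CC$, which sends $(x,0,y,y)$ to $(0,x,y\oplus x,y\oplus x)$, and swap the first two wires. The result is $e(-ax)\ket x\ket0\psi$. Hence $a\in A_1$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
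The entries are classes and are distinct by Propositions~\ref{prop:closed} and~\ref{prop:distinct}. Theorem~\ref{thm:generic} covers non-exceptional classes. Lemma~\ref{lem:easy} reduces the exceptional ones to the monomial case, which Theorems~\ref{thm:nonaffine} and~\ref{thm:affine} settle.

For the generators, any class containing $\sqrt{\mathrm{SWAP}}$ is non-exceptional. It is therefore determined by the connected group of symmetries of its generators, which gives the first three rows. The Toffoli and Fredkin rows follow from Theorem~\ref{thm:nonaffine}. The gates $C_3$ and $D_{1/4}$ generate the one-qubit Clifford group, which gives $\cl{Cl}$ together with CNOT. The other rows follow from their definitions and Theorem~\ref{thm:AGS}.
\end{proof}

One class lies in another exactly when its generators do, so the table also determines the order of the lattice. For the chain families this takes a simple form.

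\begin{corollary}\label{cor:order}
Order the types as $\cl{Diag}<\cl{Not}<\cl{Orth}<\cl{Aff}$. The conjugate of an entry $\cl F(A)$ by $D_\theta$ lies in an entry $\cl G(B)$ if and only if $\cl F\le\cl G$, $A_j\subseteq B_j$ for all $j$, and the following condition holds:
\[
\begin{array}{c|cccc}
\cl F&\cl{Diag}&\cl{Not}&\cl{Orth}&\cl{Aff}\\\hline
\text{condition}&\text{none}&2\theta\in B_1&4\theta\in B_3&2\theta\in B_2
\end{array}
\]
\end{corollary}
\begin{proof}
Apply~\eqref{eq:twist} to the generators. The weight changes of $X$, $T_4$ and CNOT are $1-2x$, $2\epsilon_1-4\epsilon_2+4\epsilon_3$ and $x_1-2x_1x_2$, where $\epsilon_j$ is the $j$-th elementary symmetric polynomial. For a doubling chain $B$, the displayed condition implies the conditions on the lower coefficients.
\end{proof}

Every reversible class is generated by one gate~\cite{AGS}. For qubits there are exceptions.

\begin{corollary}
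A class is generated by one gate unless it is conjugate to $\cl{Diag}(A)$ or $\cl{Not}(A)$ with every $A_j\ne0$, or to $\cl{Orth}(A)$ or $\cl{Aff}(A)$ with every $A_j$ finite of even order. These exceptions are not finitely generated.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:loose}, finitely many generators can be replaced by their tensor product. Closed subgroups of $SO(3)$ and $\T$ are topologically finitely generated, so only the chain families need attention.

For $k\ge4$, the gates of arity at most $k$ generate the class of the same type whose chain agrees with $A$ up to index $k$. After that index, this chain continues with $0$ for $\cl{Diag}$ and $\cl{Not}$, and with $2^{j-k}A_k$ for $\cl{Orth}$ and $\cl{Aff}$. Every chain is eventually constant. So this continuation equals $A$ for some $k$ exactly when the eventual group is trivial in the first case, and is $\T$ or of odd order in the second.
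\end{proof}

As a check, one can count the conjugates of our entries inside $\cl{Cl}$. The entries $\cl{Prod}(\Lambda)$ give the $30$ subgroups of the octahedral group. The types $\cl{Diag}$, $\cl{Not}$, $\cl{Orth}$ and $\cl{Aff}$ give $6$, $9$, $4$ and $6$ classes. With $\cl{Cl}$ and $\cl{Cl}_4$, the total is the $57$ of~\cite{GS}.

The classification does not bound the number of ancillas that a generating set needs. Such bounds, the finer lattice for basis-state ancillas, and local dimensions above two are not treated here.

\end{document}
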